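# Categorical Enumerative Invariants and Quantum BCOV Theory

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the categorical enumerative invariants (CEI) of a simply connected projective Calabi–Yau threefold equal the correlators of Costello–Li's quantum BCOV theory, in all genera and with all descendants.

The main step is to show that the categorical partition function is local: it is the effective action of a renormalized field theory on the threefold. We then identify the classical limit with Kodaira–Spencer gravity, and show that every quantization satisfying the dilaton equation has these correlators.

## 1 Introduction

The higher genus B-model of a Calabi–Yau threefold has two mathematical definitions. One starts from the derived category and sums over ribbon graphs. The other quantizes Kodaira–Spencer gravity, a field theory on the threefold itself. This paper shows that they give the same numbers.

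Throughout, $X$ is a smooth, projective, simply connected complex threefold with trivial canonical bundle.

### 1.1 BCOV invariants

Kodaira–Spencer gravity was introduced by Bershadsky, Cecotti, Ooguri and Vafa [BCOV]. Costello and Li [CL1] added descendants and defined what a quantization is (Definition 3.1). Fix a holomorphic volume form $\Omega$ and put $\mathcal H=H^*(X,\wedge^*T_X)$. A quantization has correlators
$$\langle\varphi_1,\dots,\varphi_n\rangle_g,\qquad \varphi_a\in\mathcal H[[u]],\quad n\ge1,\quad 2g-2+n>0 .$$
Quantizations are not unique, and Costello and Li impose a dilaton axiom. We only need its consequence for correlators, the *dilaton equation*
$$\langle u\cdot1,\varphi_1,\dots,\varphi_n\rangle_g=(2g-2+n)\langle\varphi_1,\dots,\varphi_n\rangle_g .\tag{1}$$

### 1.2 Categorical enumerative invariants

Costello [Co2] and Căldăraru–Tu [CT] attach invariants of the same shape to a cyclic $A_\infty$-algebra $A$ with a splitting $s$ of its non-commutative Hodge filtration. These are Morita invariant [AT]. By the *CEI of $X$* we mean those of a cyclic model of $D^b(X)$, with the splitting given by the Hodge decomposition of $H^*(X,\mathbb C)$.

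Căldăraru and Tu conjecture that these are the BCOV invariants [CT, §1.3, case (E)]. We prove this for Costello–Li's definition of the latter.

**Theorem 1.1.** *There are a normalization of $\Omega$ and an identification $HH_*(X)[3]\cong\mathcal H$ with the following properties.*

*(a) There is a quantization of BCOV theory on $X$ whose correlators are the CEI of $X$, for all $g$, $n$ and all insertions.*

*(b) An arbitrary quantization has the CEI as its correlators if and only if these correlators satisfy (1).*

The identification sends the Calabi–Yau class to $1$ and the Mukai pairing to the trace pairing. On $H^3(X)$ it is a constant multiple of the Hochschild–Kostant–Rosenberg (HKR) isomorphism. On the even cohomology it includes a unipotent correction.

In particular the two free energies $F_g=\langle u\cdot 1\rangle_g/(2g-2)$ agree for every $g\ge2$. So the CEI are computed by Feynman integrals on $X$, without choosing a generator of $D^b(X)$. In the other direction, the Costello–Li free energies are derived invariants by [AT], and they satisfy the holomorphic anomaly equation by [ST].

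### 1.3 Comparison to earlier work

Shen and Tu [ST] proved the string, dilaton, divisor and holomorphic anomaly equations for CEI; see also [Tu]. We use the first two. The anomaly equation leaves a holomorphic ambiguity in each genus, so it does not identify the two theories.

Costello and Li proved uniqueness of the quantization on elliptic curves [CL1]. They also quantized the open-closed theory on flat space [CL2], and remark there that no way was known to extract a local field theory from the categorical constructions. Theorem 7.1 below does this.

Li and Wang [LW] recently gave an explicit quantization on every compact Calabi–Yau manifold, and Wang and Yan [WY] proved convergence of the Kodaira–Spencer graph integrals. Thus the existence of a quantization is not new. The new result is the comparison with CEI. We do not examine here whether the quantization of [LW] satisfies (1).

Several of our tools are borrowed:

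- Heat kernels on ribbon graphs appear in [Co1].
- Cancelling open against closed local functionals by HKR is the idea of [CL2]. We apply it to a different complex, the Koszul resolution of [CT].
- Lemma 6.1(b) is the Taylor subtraction of Epstein–Glaser renormalization.
- The reduction of uniqueness to Gelfand–Fuks cohomology follows [CL1].

## 2 A motivating example

Consider the genus zero three-point function. The string vertex $\widehat{\mathcal V}_{0,1,2}$ is a trivalent tree, and it acts as the transpose of the cup product. The invariant $F_{0,3}$ is obtained from it by inverting the Mukai pairing.

On a Dolbeault algebra the cup product is local. The Mukai pairing is a loop with a delta function on each edge, so it is undefined. Replacing the delta functions by heat kernels at time $t$ makes it finite, and it concentrates on the diagonal as $t\to0$.

We show that, among families which concentrate in this way, the Mukai pairing is homotopic to integration of differential forms. It can therefore be inverted without losing locality. The result is the local functional $\mathrm{Tr}(\mu\nu\rho)$, the cubic vertex of Kodaira–Spencer gravity. The same mechanism works for every $(g,n)$.

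**Plan of the paper.** Section 3 fixes notation. Section 4 characterizes the categorical potential by a linear equation. Section 5 builds a family of topological conformal field theories (TCFTs) from heat kernels. Sections 6 and 7 solve the linear equation locally. Section 8 computes the cohomology of local functionals, and Section 9 proves Theorem 1.1.

## 3 Preliminaries

### 3.1 Notation and conventions

We use the Koszul sign rule and usually suppress the resulting signs. Tensor products of spaces of smooth sections are completed.

Give $X$ a Ricci-flat Kähler metric. Its holonomy is $SU(3)$. By the *Bochner principle*, the holomorphic sections of a tensor bundle are the $SL_3$-invariants of its fibre.

Let $P=\bigoplus P^{i,j}$, where $P^{i,j}=\Omega^{0,j}(X,\wedge^iT_X)$. Contraction with $\Omega$ identifies $P$ with differential forms and defines $\partial$ on $P$. Put
$$\mathrm{Tr}\,\mu=\int_X(\mu\vdash\Omega)\wedge\Omega,\qquad\langle\mu,\nu\rangle=\mathrm{Tr}(\mu\nu).$$
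On forms this pairing does not depend on $\Omega$. We identify $\mathcal H$ with the harmonic elements of $P$.

The space of fields is $E=P[[u]]$, with differential $Q=\bar\partial+u\partial$. The summand $u^kP^{i,j}$ has degree $2k+i+j-2$. The summands with $i+k=m$ form a subcomplex $E_m$. A multilinear functional on $E_{m_1}\times\dots\times E_{m_n}$ has *type* $(m_1,\dots,m_n)$ and *weight* $\sum(m_a-1)$. A functional is *local* if it is the integral of a polydifferential operator with smooth coefficients.

Let $R$ be the algebra of smooth forms on $(0,\infty]$, with coordinate $t$ (and $1/t$ at infinity) and differential $d_t$. On a Dolbeault complex with Laplacian $\square$ put
$$G=\int_0^t\bar\partial^*e^{-\tau\square}\,d\tau,\qquad H=1-[d_t+\bar\partial,G]=e^{-t\square}-dt\,\bar\partial^*e^{-t\square}.$$
On $P$ both operators commute with $\partial$. Let $\kappa\in R\otimes P\otimes P$ be the kernel of $H$. Let $\Delta$ be contraction of functionals on $E$ with $(\partial\otimes1)\kappa$, and $\{\,,\}$ the associated bracket. On local functionals we use the bracket at $t=0$. The operators $Q$ and $\Delta$ preserve weight.

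The classical BCOV action $I$ has components
$$I_n(u^{k_1}\mu_1,\dots,u^{k_n}\mu_n)=\mathrm{Tr}(\mu_1\cdots\mu_n)\int_{\overline M_{0,n}}\psi_1^{k_1}\cdots\psi_n^{k_n},\qquad n\ge3.$$
Conventions in the literature differ by $u\mapsto-u$ and by the automorphism $(-1)^i$ of $P$. We fix these signs so that $QI+\frac12\{I,I\}=0$, with $Q+\hbar\Delta$ the Fock space differential of [CT].

### 3.2 Quantizations

**Definition 3.1.** A *local theory* is a series $S=\sum\hbar^gS_{g,n}[t]$, over $n\ge1$ and $2g-2+n>0$, of symmetric $n$-linear functionals on $E$ of degree zero, such that:

- each $S_{g,n}[t]$ has an asymptotic expansion in local functionals as $t\to0$;
- modulo terms independent of the fields,
$$(d_t+Q+\hbar\Delta)S+\tfrac12\{S,S\}=0.\tag{2}$$

It is a *quantization* if it has weight zero and $S_{0,n}[t]\to I_n$ as $t\to0$. Its *correlators* are the restrictions of $S_{g,n}[\infty]$ to $\mathcal H[[u]]$.

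The $dt$-part of (2) is the renormalization group flow, and the rest is the quantum master equation. So this is the notion of quantization in [CL1, §3].

Order the pairs $(g,n)$ first by $2g-2+n$ and then by $g$. We use the following results of renormalization theory [Co3, Chapters 2 and 5], [CL1].

**(R1)** Suppose the earlier terms satisfy the flow equation and the locality condition. Then there is an $S_{g,n}$ satisfying both, unique up to adding a local functional.

**(R2)** If moreover (2) holds at all earlier pairs, its $(g,n)$ component is a local functional independent of $t$.

**(R3)** Suppose two quantizations agree below genus $g\ge1$. Their difference in genus $g$ tends, as $t\to0$, to a local functional $Y$ closed under $Q+\{I,-\}$. The difference is the sum over trees with one vertex $Y$ and all other vertices $I$. If $Y$ is exact, a homotopy of quantizations makes the two agree through genus $g$. Homotopies preserve correlators.

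### 3.3 Properties of CEI

The CEI of $X$ vanish unless the insertions have total degree zero in the grading above [CT, Appendix A]. The genus zero three-point function has no descendants. With the Mukai pairing it forms a Frobenius algebra, whose unit is, up to sign, the Calabi–Yau class $\omega\in HH_3(X)$.

Shen and Tu [ST, §1.3] prove (1) with $\omega$ in place of $1$, and the *string equation*
$$\langle\omega,\varphi_1,\dots,\varphi_n\rangle_g=\sum_a\langle\varphi_1,\dots,[u^{-1}\varphi_a]_+,\dots,\varphi_n\rangle_g$$
for $2g-2+n>0$. Both equations are unchanged under $(\omega,u)\mapsto(-\omega,-u)$. We choose the sign of $\omega$ to match our $u$.

## 4 The abstract potential as a flat section

Let $(L,b,B)$ be a mixed complex with a pairing $M$, in the sense of [CT, §3.2]. Write $L_+=L[[u]]$ and $L_-=L[u^{-1}]$. For a map $p:L\to N$ of mixed complexes which preserves pairings, put
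$$\mathfrak M(L,N)=\Big(\bigoplus_{k,l\ge0}\mathrm{Hom}\big(\mathrm{Sym}^k(L_+[1]),\mathrm{Sym}^lN_-\big)\Big)[\hbar^{\pm1}][[\lambda]].$$
We allow only maps involving finitely many powers of $u$. The differential is $D=\eth+\iota+\hbar\Delta$, as in [CT, §4.2]:

- $\eth$ is induced by $b+uB$;
- $\iota$ turns an output into an input by pairing it with $p(-)$;
- $\Delta$ contracts two outputs $x,y$ to $\langle Bx_0,y_0\rangle$.

The *input-free part* $k=0$ is a quotient complex, the Fock space of $N$.

On $\mathfrak A(L)=\mathfrak M(L,L)$ define
$$\Psi\star\Phi=\sum_{r\ge0}\hbar^r\,\Psi\circ_r\Phi .$$
Here $\circ_r$ feeds $r$ outputs of $\Phi$ into inputs of $\Psi$ through $x\mapsto Bx_0$, in all possible ways. This product is associative, since either triple product is the sum over all matchings of outputs with inputs of factors to their left.

The operator $\delta_M=\iota+\hbar\Delta$ is a derivation of $\star$. Indeed, the terms of $\iota\Psi\star\Phi$ in which $\Phi$ feeds the new input account for the terms of $\hbar\Delta(\Psi\star\Phi)$ joining an output of $\Psi$ to one of $\Phi$. The same formula, with $p$ applied to the unused outputs of $\Phi$, makes $\mathfrak M(L,N)$ a right dg module over $\mathfrak A(L)$.

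The Lie algebra $\widehat{\mathfrak h}$ of [CT] is the part $k\ge1$, with bracket $\hbar^{-1}[\,,]_\star$. If $L$ is a TCFT, the combinatorial string vertices give a Maurer–Cartan element $\widehat\beta\in\widehat{\mathfrak h}$. Put $a=\pm\widehat\beta/\hbar$, with the sign for which the element $\bar\iota\beta$ of [CT] corresponds to $\iota\beta/\hbar$. Then $Da+a\star a=0$, so
$$\nabla Z=DZ-(-1)^{|Z|}Z\star a$$
is a differential on $\mathfrak M(L,N)$.

We use the following observation twice.

**Lemma 4.1.** *Let $n\ge1$. Suppose that turning a single output into an input is always a quasi-isomorphism, before symmetrizing and adjoining the variables $u^{-1}$. Then the part $k+l=n$ is acyclic for $\eth+\iota$.*

*Proof.* Label the arguments. The complexes indexed by the possible sets of inputs form a commutative $n$-cube of quasi-isomorphisms, whose total complex is acyclic. Adjoining the $u^{-1}$ preserves acyclicity, by the filtration by polynomial degree. Finally take invariants under the symmetric group. ∎

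The Weyl algebra of $L((u))$ acts on the Fock space. A splitting $s$ gives a map $\Psi^s$, which applies products of the operators $s(\gamma)u^{-k}$ to the vacuum. The CEI are the coefficients of $\log(\Psi^s)^{-1}\mathcal D_{\rm abs}$, where $\mathcal D_{\rm abs}$ is the abstract potential [CT, §6].

**Proposition 4.2.** *Let $L$ be defined over $\mathbb C$, with finite-dimensional homology on which $M$ is nondegenerate. Let $a\in\lambda\mathfrak A(L)$ be a Maurer–Cartan element whose terms all have an input, and let $p$ be a quasi-isomorphism.*

*(a) There is an even $\nabla$-closed $Z=1+O(\lambda)$ in $\mathfrak M(L,N)$, unique up to scalars and coboundaries. Write $\mathcal D(L,N)$ for the class of its input-free part, up to scalars.*

*(b) $\mathcal D(L,N)=p_*\mathcal D(L,L)$. If $p$ is a map of TCFTs, this also equals $\mathcal D(N,N)$.*

*(c) For $L=C_*(A)[3]$ we have $\mathcal D(L,L)=\mathcal D_{\rm abs}$.*

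*(d) Suppose $M-M'=dh$, where $h$ is symmetric and $B$ is self-adjoint for $h$. Then $a'=e^{\delta_h}a$ is a Maurer–Cartan element for $M'$, and it defines the same CEI.*

*Proof.* (a) Filter by $k+l$. Lemma 4.1 shows that modulo $\lambda$ the cohomology consists of the scalars, which are even. Induction on the power of $\lambda$ gives existence and uniqueness.

(b) Pushing forward outputs along $p$ is a chain map $\mathfrak M(L,L)\to\mathfrak M(L,N)$. For a map of TCFTs, pulling back inputs is a chain map $\mathfrak M(N,N)\to\mathfrak M(L,N)$. Apply uniqueness.

(c) By definition $\mathcal D_{\rm abs}=e^{\beta/\hbar}$, where $\beta$ solves the master equation and $\iota\beta/\hbar$ is gauge equivalent to $a$. We have $De^{\beta/\hbar}=e^{\beta/\hbar}\star\iota\beta/\hbar$. Multiplying $e^{\beta/\hbar}$ on the right by the gauge transformation gives a $\nabla$-closed element. The input-free part is unchanged, because the gauge transformation is $1$ plus terms with inputs.

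(d) The formula for $\delta_M$ defines a derivation $\delta_h$. It lowers the number of outputs, commutes with $\delta_M$, and satisfies $[\eth,\delta_h]=\delta_M-\delta_{M'}$. So $e^{\delta_h}$ is an isomorphism between the two dg algebras. On Fock spaces it induces $e^{\hbar\Delta_h}$, which fixes the vacuum.

Write a cycle of $L((u))$ as $v_-+v_+$, with $v_+\in uL_+$. It acts by multiplication by $v_-$ plus contraction with $\hbar M(v_+,-)$. Since $\eth v_+=-uBv_0$, the map $e^{\hbar\Delta_h}$ intertwines the actions for $M$ and $M'$ up to the homotopy $\hbar\,h(v_+,-)$. Hence it commutes with $\Psi^s$ on homology. ∎

## 5 A family of TCFTs

### 5.1 Degenerate copairings

Let $V$ be a dg $R$-module with a closed symmetric tensor $K\in V\otimes V$. Suppose we are given cyclic multilinear forms $J_n$, $n\ge3$, with
$$dJ+\tfrac12\{J,J\}_K=0.\tag{3}$$
The degrees and symmetries are those of a cyclic $A_\infty$-algebra of dimension three, but $K$ need not be invertible. Contracting $J_{n+1}$ with $K$ defines an $A_\infty$-structure on $V$.

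Adjoin a strict unit $\mathbf 1$. Let $L(V)$ be the shifted normalized Hochschild complex of the result, with the word consisting of $\mathbf 1$ alone omitted. It is spanned by the words $a_0[a_1|\dots|a_n]$ and $\mathbf 1[a_1|\dots|a_n]$ having at least one *letter* $a_i\in V$.

**Proposition 5.1.** *The ribbon graph formulas make $L(V)$ a positive boundary TCFT. If $V=A$ is a unital cyclic $A_\infty$-algebra, then $\mathbf 1\mapsto1_A$ is a quasi-isomorphism of TCFTs $L(A)\to C_*(A)[3]$.*

*Proof.* Recall the action of a black-and-white graph [WW]. The letters are attached along the incoming cycles, and a unit becomes an unlabelled leaf. The graph is then reduced. An unlabelled leaf at a trivalent black vertex is erased together with that vertex, and one at a black vertex of higher valence gives zero. Finally one places $J$ at black vertices and $K$ on edges, and reads the outputs around the white vertices.

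Gluing of reduced graphs is an associative chain map [WW]. The TCFT identities, including those involving $B$ and the Mukai graph, are therefore identities between reduced graphs. Evaluation of reduced graphs commutes with gluing by construction, and with the differential by (3).

The inverse of $K$ could be needed only on a component with no vertices. No such component occurs, because discs are not used and every input contains a letter. For the same reason no output is $\mathbf 1$ alone.

For unital $A$ the reduction rules hold for $1_A$, so the stated map respects all operations. It is the usual comparison between the non-unital and unital Hochschild complexes, which is a quasi-isomorphism. ∎

### 5.2 The heat kernel family

Choose a Hermitian vector bundle $\mathcal V$ which split-generates $D^b(X)$, and a holomorphic volume form $\Omega_0$. Put $\mathcal A=\Omega^{0,*}(X,\mathrm{End}\,\mathcal V)$, with pairing $\int\mathrm{tr}(xy)\,\Omega_0$.

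Take $V=R\otimes\mathcal A$, and let $K$ be the kernel of $H$. Let $J_n$ be the sum over planar trivalent trees with $n$ leaves, with $\int\mathrm{tr}(xyz)\,\Omega_0$ at the vertices and $G$ on the internal edges. Equation (3) follows from $[d,G]=1-H$: the terms with $1$ cancel by associativity, and those with $H$ give the bracket.

The sum over rooted trees, with $G$ also on the root, is the $A_\infty$-morphism $f:V\to R\otimes\mathcal A$ of homotopy transfer [Ma]. Here $f_1=\mathrm{id}$, and the inverse of $f$ is $x\mapsto x\pm G(x^2)$. Writing
$$L=L(V),\qquad L_0=L(\mathcal A),$$
we obtain an isomorphism of mixed complexes $f_*:L\to R\otimes L_0$.

At $t=\infty$ the tensor $K$ lies in $A\otimes A$, where $A\subset\mathcal A$ is the space of harmonic forms. The restricted structure on $A$ is the unital cyclic minimal model of $\mathcal A$. So $L(A)$ is a sub-TCFT of $L|_{t=\infty}$, and $A$ computes the CEI of $X$.

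### 5.3 The HKR map

Let $\nabla'$ be the $(1,0)$-part of the Chern connection of $\mathcal V$, and $F$ its curvature. We use the Jaffe–Lesniewski–Osterwalder type formula (compare [BW])
$$\mathrm{ch}(a_0[a_1|\dots|a_n])=\sum_{j_0,\dots,j_n\ge0}\frac{\pm\,\mathrm{tr}\big(a_0F^{j_0}\nabla'a_1F^{j_1}\cdots\nabla'a_nF^{j_n}\big)}{(n+j_0+\dots+j_n)!}.$$

This is a map of mixed complexes $L_0\to(P,\bar\partial,\partial)$. To see this, use a local smooth frame killed by $\nabla'$. In it the Dolbeault operator is $\bar\partial+\theta$, and $F=\partial\theta$. Then $\mathrm{ch}$ is the composite of three standard maps of mixed complexes: insertion of the Maurer–Cartan element $\theta$, the generalized trace, and HKR.

The formula is compatible with restriction to open sets and with direct sums of bundles, and it is HKR for $\mathcal O_X$. It therefore induces the HKR isomorphism on Hochschild and negative cyclic homology. The splitting $s$ is the preimage of $\mathcal H\subset H(E,Q)=\mathcal H[[u]]$.

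## 6 Asymptotically local functionals

### 6.1 Definition and basic properties

Embed $X$ in Euclidean space, with coordinates $x^i$. The differences $x_a^i-x_b^i$ generate the ideal of the small diagonal in $X^N$.

Let $T_t$, $t\in(0,\infty]$, be a smooth family of distributions on $X^N$ with values in a vector bundle. Call it *asymptotically local* if for each $j$ there are a number $c$ and a continuous seminorm such that
$$|\partial_t^jT_t(\sigma\varphi)|\le C_\sigma\,t^{r/2-c}\,\|\varphi\|\qquad(t\le1)$$
for every $r$ and every monomial $\sigma$ of degree $r$ in the differences. Write $\mathcal K$ for the forms in $t$ with such coefficients.

**Lemma 6.1.**

*(a) $\mathcal K$ is preserved by precomposition with $G$, $H$ and polydifferential operators. Contracting elements of $\mathcal K$ along a connected graph, with kernels of $H$ on the edges, gives an element of $\mathcal K$.*

*(b) Every one-form in $\mathcal K$ has a $d_t$-primitive in $\mathcal K$. The constant families in $\mathcal K$ are the distributions supported on the diagonal.*

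*(c) If $d_tT\in\mathcal K$, and $T_t\to0$ away from the diagonal as $t\to0$, then $T\in\mathcal K$.*

*Proof.* (a) By the Gaussian estimates for heat kernels, a monomial of degree $r$ times the kernel of $H$ is $O(t^{r/2-c})$ in any given $C^m$ norm, with $c$ independent of $r$. The same holds for its $t$-derivatives.

For large $r$, integrating in $t$ gives this bound for the kernel of $G$. For the remaining $r$ it suffices that $G$ is uniformly bounded on smooth sections. The kernel of a polydifferential operator is killed by all monomials of large degree.

Since the graph is connected, any difference of two variables is a sum of differences, each internal to one factor or one kernel. Expand $\sigma$ accordingly and multiply the estimates.

(b) Given $T\,dt$, choose $r\ge2c$. By Taylor's formula,
$$\varphi=\Pi\varphi+\sum_\sigma\sigma\varphi_\sigma,$$
where the $\sigma$ have degree $r$, $\Pi\varphi$ depends only on the $(r-1)$-jet of $\varphi$ along the diagonal, and all terms depend continuously on $\varphi$. Take the primitive
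$$\varphi\mapsto\int_0^tT_\tau(\varphi-\Pi\varphi)\,d\tau-\int_t^1T_\tau(\Pi\varphi)\,d\tau .$$
It has polynomial growth in $1/t$. Its second term vanishes on multiples of monomials of degree at least $r$, so it lies in $\mathcal K$.

A constant family lies in $\mathcal K$ exactly when all monomials of large degree kill it.

(c) Subtract the primitive from (b). The difference is constant and supported on the diagonal. ∎

For holomorphic vector bundles $V_1,\dots,V_N$, let $\mathcal L$ be the sheaf of holomorphic polydifferential operators $V_1\times\dots\times V_N\to K_X$ modulo total derivatives. Integration by parts exhibits it as an increasing union of vector bundles, filtered by order.

An element of $\Omega^{0,q}(X,\mathcal L)$ defines a local functional on the Dolbeault complexes of the $V_a$. We say it has *holomorphic type* and *Dolbeault degree* $q$.

**Lemma 6.2.** *The following inclusions are quasi-isomorphisms:*
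$$\Omega^{0,*}(X,\mathcal L)\subset\{\text{local functionals}\}\subset\{\text{distributions supported on the diagonal}\}\subset\mathcal K.$$

*Proof.* The last one is Lemma 6.1(b). For the others use holomorphic coordinates $z_1,z_2-z_1,\dots,z_N-z_1$. The two middle complexes become tensor products of three factors: a smooth or distributional Dolbeault complex in $z_1$, the holomorphic normal derivatives, and a Koszul complex on the antiholomorphic normal derivatives. The last factor has cohomology $\mathbb C$. By the Dolbeault lemma, the first three complexes are global sections of soft resolutions of $\mathcal L$. ∎

### 6.2 A local HKR theorem

Let $\mathcal K(k,l)$ be the complex of $R$-linear functionals on $L^{\otimes k}\otimes P^{\otimes l}$ which lie in $\mathcal K$ for each choice of word lengths. It is a complex by Lemma 6.1(a).

Let $\mathrm{Loc}(k,l)$ be the complex of functionals on $L_0^{\otimes k}\otimes P^{\otimes l}$ whose components are supported on the small diagonal. We assume $k+l\ge1$.

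**Proposition 6.3.** *The map $f^*:\mathrm{Loc}(k,l)\to\mathcal K(k,l)$ is a quasi-isomorphism. So is precomposition with $\mathrm{ch}$ in one argument, $\mathrm{Loc}(k,l)\to\mathrm{Loc}(k+1,l-1)$.*

*Proof.* The filtration by the number of letters is complete. On its graded pieces $f^*$ is the last inclusion of Lemma 6.2. This proves the first statement.

By the same filtration we may replace $\mathrm{Loc}(k,l)$ by its subcomplex of holomorphic type, which $\mathrm{ch}$ preserves. Each degree now involves finitely many word lengths. Filter by Dolbeault degree, which removes the curvature terms of $\mathrm{ch}$. The graded pieces are global sections of bounded below complexes of soft sheaves, so we may work in a chart where $\mathcal V$ is trivial.

There they are sums of copies of
$$C^\infty\otimes_{\mathbb C[\zeta]}\big(\mathsf C^{\otimes k}\otimes\mathsf P^{\otimes l}\big).$$
Here $\mathsf C$ is the graded dual of the non-unital Hochschild complex of matrices over $\mathbb C[z]$, and $\mathsf P$ is the graded dual of polynomial forms. The variables $\zeta=(\zeta^1,\zeta^2,\zeta^3)$ act as total derivatives.

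The second factor consists of free $\mathbb C[\zeta]$-modules, because every word has a letter. As $\mathbb C[\zeta]$ has finite global dimension, tensoring preserves quasi-isomorphisms between such complexes.

By Morita invariance in characteristic zero, restricting the new argument to scalar matrices is a quasi-isomorphism. After this restriction, $\mathrm{ch}$ becomes $\operatorname{rank}\mathcal V$ times the HKR map of $\mathbb C[z]$, which is also a quasi-isomorphism. ∎

### 6.3 The Mukai pairing

Let $\mathcal Y$ be either $\mathcal K(2,0)$ or the complex of maps $L_0\to P$ which are polydifferential in each word length. It has a circle operator $B'$, the difference of the circle operators on its two arguments. The kernel of $B'$ consists of the forms for which $B$ is self-adjoint, or of the maps commuting with the circle operators.

**Lemma 6.4.** *The inclusion $\ker B'\to(\mathcal Y[[u]],d+uB')$ is a quasi-isomorphism.*

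*Proof.* Filter by the number $N$ of letters in the first argument. On words with $N$ letters, the Hochschild complex is the cone of $1-\tau$ on $V^{\otimes N}$, where $\tau$ is the cyclic permutation, and $B$ is the norm map.

Split $V^{\otimes N}$ into its $\tau$-invariants and their complement. On the complement $B=0$, and $(1-\tau)^{-1}$ contracts both sides. On the invariants the cone is induced from a complex by tensoring with $\mathbb C[B]/B^2$. The corresponding part of $\mathcal Y$ then has the form $\mathcal Y'\otimes\mathbb C[B']/B'^2$, for which the claim is immediate. ∎

The Mukai pairing $M$ of the TCFT $L$ lies in $\mathcal K(2,0)$, by Lemma 6.1(a).

**Proposition 6.5.** *There is a polydifferential map of mixed complexes $\mathrm{ch}':L_0\to P$ with the following properties. Put $p=\mathrm{ch}'f_*$ and $M'(x,y)=\langle Hpx,py\rangle$.*

*(a) $M-M'=dh$ for a symmetric $h\in\mathcal K(2,0)$ for which $B$ is self-adjoint.*

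*(b) Precomposition with $Hp$ is a quasi-isomorphism $\mathcal K(k,l)\to\mathcal K(k+1,l-1)$.*

*(c) $\mathrm{ch}'$ induces an isomorphism on homology and defines the same splitting as $\mathrm{ch}$.*

*Proof.* Consider the algebra
$$\mathfrak E=H^0\big(\mathrm{Diff}(P,P)[[u]],[Q,-]\big).$$
Taking adjoints and sending $u\mapsto-u$ defines an anti-involution $\dagger$. By Lemma 6.2 and Proposition 6.3, the map
$$e\mapsto\langle e\,\mathrm{ch}f_*(-),\mathrm{ch}f_*(-)\rangle$$
identifies $\mathfrak E$ with the cohomology of $\mathcal K(2,0)[[u]]$ in the degree of $M$. So $M$ defines an element $m=m^\dagger$ of $\mathfrak E$.

We compute $\mathfrak E$ with operators of holomorphic type. Consider $u^k$ times an operator raising the bidegree of forms by $(\alpha,\beta)$, so that $\alpha\le3$ and $\beta\ge0$. It has degree zero when $\alpha-k=\beta+k$. This number, its weight, grades $\mathfrak E$ and lies between $0$ and $3$.

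In weight zero we get the holomorphic differential operators $\Omega^i_X\to\Omega^i_X$ commuting with $\partial$. The symbol of such an operator of order $r$ is a holomorphic section of $\mathrm{Sym}^rT_X\otimes\mathrm{End}(\Omega^i_X)$. The second factor contains only trivial and adjoint representations of $SL_3$, so the Bochner principle forces $r=0$. The operators are then scalars, and commuting with $\partial$ makes these scalars equal.

Thus $m=c+(\text{nilpotent})$ with $c\in\mathbb C$. We have $c\ne0$, because the Mukai pairing on $HH_*(A)$ is nondegenerate [Sh]. The binomial series gives a square root $e=e^\dagger$ of $m$. Represent it by $\sqrt c$ plus operators of positive weight.

By Lemma 6.4, $e\circ\mathrm{ch}$ is cohomologous to a strict map of mixed complexes $\mathrm{ch}'$. The form $\langle px,py\rangle$ has class $e^\dagger e=m$, and $G$ gives a homotopy from it to $M'$. Applying Lemma 6.4 again and symmetrizing gives (a).

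For (b), $G$ gives a homotopy between $Hp$ and $p$, and $\mathrm{ch}'$ is homotopic to $e|_{u=0}\circ\mathrm{ch}$. The operator $e|_{u=0}$ is invertible, so Proposition 6.3 applies.

For (c) it remains to see that $e$ preserves $\mathcal H\subset\mathcal H[[u]]$. A component of weight $w$ raises the total form degree by $2w$. Since $H^1(X)=H^5(X)=0$, the element $e$ acts on odd cohomology by $\sqrt c$. The even cohomology has only types $(i,i)$, so positive powers of $u$ act on it by zero. ∎

The identification in Theorem 1.1 is the one induced by $\mathrm{ch}'$.

## 7 Locality of the categorical potential

Let $N$ be the continuous dual of $P$, with scalars extended to $R$ and with pairing $\kappa$. Then $N_-$ is the dual of $E$, and the Fock differential is $d_t+Q+\hbar\Delta$. The map $p:L\to N$ carries $M'$ to $\kappa$.

We may therefore form $\mathfrak M(L,N)$, with $\nabla$ defined by $a'=e^{\delta_h}a$. Its elements are functionals of Hochschild chains and fields, and $\iota$ is precomposition with $Hp$.

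We look for a series of degree zero
$$W=\sum\hbar^g\lambda^{2g-2+n}W_{g,n},\qquad W_{g,n}\in\bigoplus_{k+l=n}\mathcal K(k,l)[u_1^{-1},\dots,u_n^{-1}],$$
whose input-free part $S$ is a local theory, and such that
$$\mathcal E(W)=\hbar\,e^{-W/\hbar}\,\nabla e^{W/\hbar}\tag{4}$$
vanishes modulo terms with no arguments. The exponentials use the commutative product. We call such a $W$ a *solution*.

**Theorem 7.1.** *Solutions exist, and a solution of the equations up to any pair $(g,n)$ extends to a full solution. For every solution, the correlators of $S$ are the CEI of $X$.*

*Proof.* The expression (4) is a sum over connected graphs. Expand each term into its ingredients: the $J_n$, the form $h$, the functional $\langle p(-),-\rangle$, and components of $W$. These lie in $\mathcal K$, and they are joined by kernels of $H$ and differential operators. Each output word of a ribbon graph is fed, as a whole, into a single such functional, so the expanded graph is still connected. By Lemma 6.1(a), $\mathcal E(W)$ has coefficients in $\mathcal K$.

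Every term of $a'$ has an input. So the input-free part of $\mathcal E(W)$ is the left side of (2).

Assume the equations hold before $(g,n)$. Choose $S_{g,n}$ by (R1); it lies in $\mathcal K$ by Lemma 6.1(c). For the moment set the other components of $W_{g,n}$ to zero. The $(g,n)$ component of (4) is
$$O=(\eth+\iota)W_{g,n}+(\text{earlier terms}),$$
where $\eth$ includes $d_t$. The lowest term of $\nabla^2e^{W/\hbar}=0$ gives $(\eth+\iota)O=0$. By (R2), the input-free part of $O$ is a local functional.

Consider the cube of complexes $\mathcal K(k,l)$ with $k+l=n$, with $\mathcal K(0,n)$ replaced by the local functionals. All its edges are quasi-isomorphisms, by Lemma 6.2 and Proposition 6.5(b). By Lemma 4.1, $O$ has a primitive whose input-free part is a local functional. Subtracting it from $W_{g,n}$ completes the induction.

Now set $t=\infty$, restrict the chains to $L(A)$, and restrict the fields to $\mathcal H[[u]]$. The term of (4) with no arguments is odd, so it vanishes. The harmonic projection $\pi:N|_{t=\infty}\to\mathcal H$ is a map of mixed complexes preserving pairings, with zero differentials on the target.

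So $e^{W/\hbar}$ restricts to a $\nabla$-closed element of $\mathfrak M(L(A),\mathcal H)$. By Proposition 4.2(a) and (b), up to a scalar,
$$e^{S[\infty]/\hbar}\big|_{\mathcal H[[u]]}=(\pi p)_*\,\mathcal D(L(A),L(A)),$$
where the right side is formed with $M'$ and $a'$.

The map $(\pi p)_*$ respects the Weyl algebra actions and the vacuum. By Proposition 6.5(c) it is the inverse of $\Psi^s$. By Proposition 4.2(d) we may return to $M$ and $a$. Propositions 5.1 and 4.2(b), (c) then identify the result with the CEI potential of $A$. ∎

**Remark 7.2.** At the step $(g,n)$ we may add $(\eth+\iota)Y$ to $W_{g,n}$, for any local functional $Y$ of degree $-1$. This changes $S_{g,n}$ by $QY$.

## 8 Local functionals on a threefold

### 8.1 Cohomology of $Q$

Fix a type $(m_1,\dots,m_n)$ of weight $w$, and put $\bar m_a=\min(m_a,3)$. Let $\mathcal L^s$ be the sheaf of holomorphic local functionals of this type whose arguments have polyvector degrees adding up to $s$. Precomposition with $u\partial$ makes $\mathcal L^\bullet$ a complex.

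An element of $\Omega^{0,q}(X,\mathcal L^s)$ has degree $s+q-3-2w$. By Lemma 6.2, the $Q$-cohomology of local functionals of this type in degree zero is
$$\mathbb H^{3+2w}(X,\mathcal L^\bullet).\tag{5}$$

**Lemma 8.1.** *The complex $\mathcal L^\bullet$ is exact in degrees $s<\min\big(\sum\bar m_a,\,3(n-1)\big)$. So is its subcomplex with constant coefficients in a chart where $\Omega=dz^1dz^2dz^3$.*

*Proof.* By the filtration by order, it suffices to treat constant coefficients. Let $\zeta_a$ be the covector representing derivatives of the $a$-th argument. The complex is the tensor product, over the polynomial ring
$$\Lambda=\mathbb C[\zeta_1,\dots,\zeta_n]\big/\Big(\sum\zeta_a\Big),$$
of the truncated Koszul complexes $(\wedge^{\le\bar m_a}T^*,\zeta_a\wedge)$.

Let $s$ be the first degree with nonzero cohomology, and $\mathfrak p$ an associated prime of that cohomology. Let $U$ be the set of $a$ for which all components of $\zeta_a$ lie in $\mathfrak p$.

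After localizing at $\mathfrak p$, each factor with $a\notin U$ is homotopy equivalent to a free module in degree $\bar m_a$. So the localized complex is equivalent to a complex of free modules beginning in degree $s_0=\sum_{a\notin U}\bar m_a$.

Its Ext groups from the residue field vanish below degree $s_0+\operatorname{depth}\Lambda_{\mathfrak p}$. They are nonzero in degree $s$, since $\mathfrak p$ is associated. Hence
$$s\ge s_0+\operatorname{ht}\mathfrak p\ge s_0+3\min(|U|,n-1).$$
This is at least $\sum\bar m_a$ if $|U|<n$, and equals $3(n-1)$ otherwise. ∎

**Proposition 8.2.** *A $Q$-closed local functional of degree zero and negative weight is $Q$-exact.*

*Proof.* By (5) only $w=-1$ matters. We must show that $\mathbb H^1=0$ when $\sum m_a=n-1$. For $n\ge3$ this follows from Lemma 8.1. For $n=1$ the group is $H^1(X,K_X)=0$.

For $n=2$ the type is $(1,0)$, and the group is $H^0(X,\mathcal L^1/\mathcal L^0)$. This sheaf is filtered by the bundles
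$$(\mathrm{Sym}^rT_X\otimes T_X^*)/\mathrm{Sym}^{r-1}T_X,\qquad r\ge0.$$
They come from nontrivial irreducible representations of $SL_3$, so they have no sections. ∎

Let $\mathsf N_m$ be the derivation counting the arguments in $E_m$. For $m\ge3$ it commutes with $Q$ and $\Delta$, because $(\partial\otimes1)\kappa$ involves only polyvectors of degree at most two. So $\mathsf N_mI$ is closed under $Q+\{I,-\}$. Its term of lowest arity is the component $I_m^{\rm top}$ of $I_m$ of type $(m,0,\dots,0)$.

**Lemma 8.3.** *Let $Y$ be a $Q$-closed local functional of degree zero, weight zero and arity $n\ge4$. If $\{I_3,Y\}$ is $Q$-exact, then $Y$ is $Q$-cohomologous to a multiple of $I_n^{\rm top}$. The same holds with constant coefficients.*

*Proof.* Here $\sum m_a=n$. So $\sum\bar m_a\ge4$ unless the type is $(n,0,\dots,0)$, and by Lemma 8.1 only this type contributes to (5).

For this type the class of $Y$ is a section of $\mathcal L^3/Q\mathcal L^2$. Insert the constant polyvector $u^{n-3}\Omega^{-1}$ as first argument. This identifies the quotient with the sheaf of holomorphic local functionals $\Psi(v_2,\dots,v_n)$ of $n-1$ functions.

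Evaluate $\{I_3,Y\}$ on this constant polyvector, a divergence-free vector field $\xi$, and functions. All these fields are $Q$-closed, so
$$\sum_a\Psi(v_2,\dots,\xi v_a,\dots,v_n)=0$$
modulo total derivatives. The Euler–Lagrange expression of $\Psi(v,\dots,v)$ is therefore a function on jets of $v$ which is invariant under divergence-free vector fields.

A function with $dv\ne0$ is the first coordinate of a volume-preserving chart. So the expression depends only on the value of $v$. By homogeneity it is a constant times $v^{n-2}$. Hence $\Psi$ is a multiple of $\int v_2\cdots v_n\,\Omega$, which is the class of $I_n^{\rm top}$. ∎

### 8.2 Deformations of the classical action

Let $\mathsf{Def}$ be the cohomology of local functionals for $Q+\{I,-\}$, in degree zero and weight zero. We allow all arities $n\ge1$ and take the product over them.

Let $F_0$ be the sum over trees with vertices $I$ at $t=\infty$, restricted to $\mathcal H[[u]]$. For a cocycle $Y$, let $\overline Y$ be the variation of $F_0$ in the direction $Y$. It vanishes on coboundaries, since $Q$ and the bracket vanish on harmonic fields at $t=\infty$.

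There are three families of cocycles:

- the linear functionals $\ell$ on $E_1$ of degree zero given by pairing with harmonic elements, for which $\overline\ell=\ell$;
- the derivatives $\partial_\gamma I$, with $\gamma\in\mathbb C\,u\cdot1\oplus H^1(X,T_X)$, for which $\overline{\partial_\gamma I}=\partial_\gamma F_0$;
- the series $\sum_{m\ge3}c_m\mathsf N_mI$, for which $\overline{\mathsf N_mI}=\mathsf N_mF_0$.

The first two families each have dimension $1+h^{2,1}$, so together they have dimension $b_3(X)$.

For $\theta\in H^3(X,\wedge^3T_X)$ we have
$$F_{0,n}(u^{n-3}\theta,1,\dots,1)=\mathrm{Tr}\,\theta.\tag{6}$$
Indeed, any tree with an edge has an end vertex whose external legs all carry $1$, and the propagator kills $1$.

**Proposition 8.4.** *These three families span $\mathsf{Def}$, and $Y\mapsto\overline Y$ is injective on $\mathsf{Def}$.*

*Proof.* Suppose a combination of the three families has $\overline Y=0$. The linear term gives $\ell=0$. The quadratic term kills the $H^1(X,T_X)$-component of $\gamma$, and the cubic term of type $(2,1,0)$ kills the other component. Then (6) gives $c_m=0$. So it suffices to show that $\mathsf{Def}$ has dimension at most $b_3(X)$ modulo the third family.

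*Reduction to constant coefficients.* Let $U$ be a contractible Stein open set in a volume-preserving chart. Let $\mathcal C^\bullet(U)$ be the complex of holomorphic local functionals of weight zero on $U$, of finite order in each arity. It is graded by $s$ and has differential $u\partial+\{I,-\}$.

Let $C$ be the corresponding complex of functionals on jets at the origin. It is projective over the algebra of total derivatives. Hence $\mathcal C^\bullet(U)$ is resolved by the de Rham complex $\Omega^\bullet_{\rm hol}(U)\otimes C[3]$.

The substitution $\varphi=[u(e^{\mu/u}-1)]_+$ identifies $C$ with the reduced cochains of the dg Lie algebra of polyvector fields with the Schouten bracket [CL1]. By Cartan's formula, the total derivative along $z^i$ is $[d_C,j_i]$, where $j_i$ is contraction with $\partial/\partial z^i$. Conjugation by $\exp(\sum dz^ij_i)$ therefore turns the de Rham complex into a tensor product of complexes.

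It follows that $H^s(\mathcal C^\bullet(U))=H^{s+3}(C)$, and that every class has a representative with constant coefficients. The Lie algebra $\mathfrak{sl}_3$ acts reductively in each arity, and trivially on cohomology by Cartan's formula. So the representative may be taken $SL_3$-invariant.

*The local computation.* Take such a cocycle of degree $s\le3$, and consider its term of lowest arity $n$ modulo $Q$-exact terms. By Lemma 8.1 the possibilities are
$$n=1,\ s\le1;\qquad n=2,\ s=2;\qquad n\ge3,\ s=3.$$
For $n\le3$ there are at most two independent covectors $\zeta_a$. By the first fundamental theorem of invariant theory, the invariants are then built from contractions and the determinant of three vectors. A contraction of $\zeta_a$ with the $a$-th argument is a divergence, so it gives a $Q$-exact term.

For $s=0$ the only invariant is $uv\mapsto\int v\,\Omega$. For $s=1$ there is none. For $s=2$ every contraction is a divergence, since $\zeta_1=-\zeta_2$. So $H^0$ is contained in the constant local system $\mathbb C$, and $H^1=H^2=0$.

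For $s=n=3$ there remain the determinants of types $(3,0,0)$, $(2,1,0)$, $(1,1,1)$, and the expression
$$\zeta_2(\xi_1)\,\zeta_3(\xi_2)\,\zeta_1(\xi_3)$$
of type $(1,1,1)$. Subtracting multiples of $\mathsf N_3I$ and $\partial_{u\cdot1}I$, we may assume that the cubic term $Y_3$ has type $(1,1,1)$.

Evaluate the cocycle condition in type $(2,0,1,1)$ on divergence-free fields $\rho,v,\xi,\eta$. It gives
$$Y_3(\partial(\rho v),\xi,\eta)=0.$$
Take plane waves with generic covectors summing to zero. Then $\partial(\rho v)$ is a generic divergence-free plane wave. So the two remaining coefficients vanish, as they multiply invariants of different orders.

For $n\ge4$ apply Lemma 8.3 and subtract a multiple of $\mathsf N_nI$. Finally, $\partial_{u\cdot1}I$ is exact on $U$. To see this, differentiate the classical master equation along the field $z^1\partial/\partial z^1$, whose image under $Q$ is $\pm u\cdot1$. Hence the third family surjects onto $H^3(\mathcal C^\bullet(U))$.

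*Globalization.* Cover $X$ by finitely many small convex balls, so that all nonempty intersections are open sets of the above kind. The Čech complex of $\mathcal C^\bullet$ computes $\mathsf{Def}$ in total degree three. Its spectral sequence has $E_2^{q,s}=H^q(X;H^s)$, with coefficients in the local systems just computed.

So the kernel of $\mathsf{Def}\to H^3(\mathcal C^\bullet(U))$ has dimension at most $\dim H^3(X,\mathbb C)$. Since the third family surjects onto the target, the required bound follows. ∎

## 9 Proof of the main theorem

### 9.1 Proof of part (a)

We run the induction of Theorem 7.1, using the freedom in Remark 7.2.

**Negative weights.** Suppose the terms of $S$ before $(g,n)$ have nonnegative weights. By (R1) and (2), the negative weight part of $S_{g,n}$ is then a $Q$-closed local functional. By Proposition 8.2 we can remove it. We do this at every step.

All weights are now nonnegative, and (2) respects weight. So the weight zero part $S^{(0)}$ of $S$ is itself a local theory.

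**The cubic term.** The functional $S_{0,3}$ is local and independent of $t$. The one-input component of (4) says that $\iota S_{0,3}$ is cohomologous to the functional $C\in\mathcal K(1,2)$ obtained from $\widehat{\mathcal V}_{0,1,2}$ by applying $p$ to both outputs.

This string vertex is a tree. So $(f^{-1})^*C$ is a composite of $G$, $H$ and differential operators, and it extends smoothly to $t=0$. By Lemma 6.1(c), integration over $[0,t]$ gives a homotopy in $\mathcal K$ to its value at $0$.

Up to a nonzero constant, that value is the cup product
$$\sum_i\pm\int_X\mathrm{tr}\big(a_0\,\widehat\mu(a_1,\dots,a_i)\,\widehat\nu(a_{i+1},\dots,a_n)\big)\,\Omega_0 .$$
Here $\widehat\mu$ is the Hochschild cochain corresponding to $\langle\mathrm{ch}'(-),\mu\rangle$ under the trace pairing.

Its class lies in $H(\mathrm{Loc}(1,2))\cong H(\mathrm{Loc}(0,3))$, where in degree zero the weight equals the Dolbeault degree. To find its weight zero part, we may replace $\mathrm{ch}'$ by a constant multiple of $\mathrm{ch}$, drop the curvature terms, and restrict to scalar letters, as in Proposition 6.3. Then $\widehat\mu$ is a constant multiple of the HKR cochain of $\mu$. The antisymmetrized cup product of HKR cochains is the wedge product.

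Hence $S^{(0)}_{0,3}$ is cohomologous to a nonzero multiple of $I_3$. Viewed on differential forms, the construction so far does not involve $\Omega$, while $I_3$ scales inversely to $\Omega$. We normalize $\Omega$ so that the multiple is $1$, and arrange that $S^{(0)}_{0,3}=I_3$.

**The higher classical terms.** Let $I_n[t]$ be the sum over trees with vertices $I$ at scale $t$. Suppose $n\ge4$ and $S^{(0)}_{0,n'}=I_{n'}[t]$ for all $n'<n$. Complete the construction to some solution, with nonnegative weights.

Then $Y=S^{(0)}_{0,n}-I_n[t]$ is a $Q$-closed local functional. The $(0,n+1)$ component of (2), as $t\to0$, shows that $\{I_3,Y\}$ is $Q$-exact. By Lemma 8.3, $Y$ is cohomologous to $c\,I_n^{\rm top}$ for some $c$. By Theorem 7.1, on insertions of total weight zero, the genus zero $n$-point CEI equals
$$F_{0,n}+c\,I_n^{\rm top}.$$

Take first $n=4$. Choose $\mu\in H^2(X,T_X)$ and $\nu\in H^1(X,\wedge^2T_X)$ with $\mathrm{Tr}(\mu\nu)\ne0$. Then
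$$\langle u\cdot1,1,\mu,\nu\rangle_0=\mathrm{Tr}(\mu\nu)=\langle1,\mu,\nu\rangle_0 .$$
The class $\omega$ is a multiple of $1$, so the dilaton equation for CEI gives $\omega=1$.

For any $n\ge4$, the string equation now gives
$$\langle u^{n-3}\theta,1,\dots,1\rangle_0=\mathrm{Tr}\,\theta .$$
Comparing with (6) yields $c=0$, so $Y$ is exact. Return to the step $(0,n)$, remove $Y$, and continue the induction. In the limit $S^{(0)}$ is a quantization.

**The correlators.** The correlators of $S$ are the CEI. It remains to show that these have weight zero, so that they are also the correlators of $S^{(0)}$.

Consider insertions $u^{k_a}\mu_a$ with $\mu_a\in H^{j_a}(X,\wedge^{i_a}T_X)$. If their total degree is zero, their total weight is $\frac12\sum(i_a-j_a)$. The string equation removes an insertion $1$ without changing this sum. So we may assume either that no insertion is $1$, or that the correlator is $\langle1,\mu,\nu\rangle_0=\mathrm{Tr}(\mu\nu)$. The latter has weight zero.

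Every class in $\mathcal H$ has $i=j$ or $i+j=3$. So $1$ is the only insertion of negative degree. If it does not occur, every insertion has degree zero, which forces $i_a=j_a$. This proves (a). ∎

### 9.2 Proof of part (b)

The CEI satisfy (1), so the condition is necessary.

Conversely, let $S'$ be a quantization whose correlators satisfy (1). It agrees with $S^{(0)}$ in genus zero. Suppose that, after a homotopy, they agree below genus $g\ge1$, and let $Y\in\mathsf{Def}$ be the class from (R3). Then $\overline Y$ is the difference of the genus $g$ correlators.

For $n\ge1$ put
$$(\mathfrak D\Phi)(\varphi_1,\dots,\varphi_n)=\Phi(u\cdot1,\varphi_1,\dots,\varphi_n)-n\,\Phi(\varphi_1,\dots,\varphi_n).$$
Equation (1) for the two quantizations gives
$$\mathfrak D\overline Y=(2g-2)\overline Y.$$

In genus zero it gives $\mathfrak DF_0=-2F_0$. So $\mathfrak D$ acts by $-1$ on $\ell$ and on $\partial_\gamma F_0$, and by $-2$ on $\mathsf N_mF_0$. By Proposition 8.4,
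$$(\mathfrak D+1)(\mathfrak D+2)\overline Y=0.$$
Since $2g-2\ge0$, we get $\overline Y=0$. By Proposition 8.4 again, $Y$ is exact.

By (R3), a further homotopy makes the two quantizations agree through genus $g$. Homotopies preserve correlators, so by induction the correlators of $S'$ are the CEI in every genus. ∎
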